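\documentclass[11pt]{amsart}
\usepackage[text={400pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\Jst}{J_{\mathrm{star}}}
\newcommand{\Jcl}{J_{\mathrm{clause}}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
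\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The replica symmetric phase of random $K$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the replica symmetric formula for the free energy of random $K$-SAT is exact, for every $K\ge3$, every clause density and every temperature, including zero. The formula holds if and only if the complexity at Parisi parameter $1$ is nonnegative. This establishes, in variational form, the description of the condensation threshold predicted in \cite{KMRSZ}. We deduce the Monasson-Zecchina formula for the number of solutions at all but countably many densities below this threshold.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\ge3$ be an integer and let $\al>0$. Denote by $\Phi_N$ a formula on $N$ variables made of $\lfloor \al N\rfloor$ independent clauses, each of which is the disjunction of $K$ literals with uniform signs on $K$ distinct, uniformly chosen variables. For $\si\in\{\pm1\}^N$, let $H_N(\si)$ be the number of clauses violated by $\si$. The limit free energy
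\begin{equation}\label{e.f}
f(\al,\beta):=\lim_{N\to\infty}\frac1N\E\log\sum_{\si}\exp(-\beta H_N(\si))
\end{equation}
exists for every $\beta\in(0,\infty)$ by \cite{BGT}, and we set $f(\al,\infty):=\inf_\beta f(\al,\beta)$. Monasson and Zecchina \cite{MZ} proposed a replica symmetric formula for this quantity. Krzakala, Montanari, Ricci-Tersenghi, Semerjian and Zdeborov\'a \cite{KMRSZ} predicted that the formula remains exact up to a \emph{condensation threshold}, at which a certain complexity becomes negative. For $\beta=\infty$, numerical evaluation places this threshold near $3.86$ when $K=3$ and near $9.55$ when $K=4$; see \cite{MRS}.

\smallskip

The corresponding question for Gaussian models is well understood. Mourrat and Panchenko \cite{MP} express the enriched free energy of such models by a Hopf-Lax formula, that is, as an infimum over trial measures. The functional being minimized is convex \cite{AC}, so that a given trial measure is optimal as soon as it passes a first-order test. For diluted models, the M\'ezard-Parisi formula has recently been proved \cite{OAI1}, and its zero-temperature form identifies the satisfiability threshold \cite{Pan26}. Here the infimum runs over hierarchies of every depth, and no comparable convexity is available. Such a formula does not by itself exclude that a replica symmetric solution passes the test of \cite{KMRSZ} and is nevertheless beaten by a deeper hierarchy.

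\smallskip

We prove that this never happens in random $K$-SAT. To state the result, fix $\beta\in(0,\infty]$ and write $b:=1-e^{-\beta}$. Let $d_0,d_1$ be independent Poisson variables with mean $\al K/2$. For an array $x$ with entries $x_{s,j,k}$ and $x_k$ in $[0,1]$, set
\begin{gather*}
X_s(x):=\prod_{j=1}^{d_s}\Bigl(1-b\prod_{k=1}^{K-1}x_{s,j,k}\Bigr)\quad(s=0,1),\\
V(x):=X_0(x)+X_1(x),\qquad U(x):=1-b\,x_1\cdots x_K.
\end{gather*}
Each entry stands for the probability that a literal is false when its clause is absent. A probability measure $\pi$ on $(0,1)$ is a \emph{replica symmetric solution} if $X_0(x)/V(x)$ has law $\pi$ when the entries are independent with law $\pi$. The Monasson-Zecchina formula is
\begin{equation}\label{e.B}
\BB(\pi):=\E\log V(x)-\al(K-1)\E\log U(x).
\end{equation}
A \emph{refinement} of $\pi$ is the law $\nu$ of a pair $(x,y)\in(0,1)\times[0,1]$ such that $x$ has law $\pi$ and $\E[y\mid x]=x$. Filling two arrays $x$ and $y$ with independent copies of this pair, and writing $\varphi(t):=t\log t$, we define the \emph{complexity}
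\begin{equation}\label{e.Sigma}
\Sigma(\nu):=\al(K-1)\,\E\varphi\Bigl(\frac{U(y)}{U(x)}\Bigr)-\E\varphi\Bigl(\frac{V(y)}{V(x)}\Bigr).
\end{equation}
All these expectations are finite by Lemma~\ref{l.moments} below. We call $\nu$ \emph{stationary} if, for every bounded measurable $g$,
\begin{equation}\label{e.stationary}
\int g\,d\nu=\E\Bigl[\frac{V(y)}{V(x)}\,g\Bigl(\frac{X_0(x)}{V(x)},\frac{X_0(y)}{V(y)}\Bigr)\Bigr].
\end{equation}
This is the one-step cavity equation at Parisi parameter $1$. Finally, $\pi$ determines a Gibbs measure $\mu$ on the random tree which is the local limit of $\Phi_N$ (see Subsection~\ref{ss.tree}). We set
\[
\chi_n:=\E\sum_{|w|=n}\Cov_\mu(\si_o,\si_w)^2,
\]
where the sum is over the variables separated from the root $o$ by $n$ clauses.

\begin{theorem}\label{t.main}
Let $K\ge3$, $\al>0$ and $\beta\in(0,\infty]$. For every replica symmetric solution $\pi$, the following statements are equivalent.
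\begin{enumerate}
\item We have $f(\al,\beta)=\BB(\pi)$.
\item We have $\Sigma(\nu)\ge0$ for every refinement $\nu$ of $\pi$.
\item We have $\limsup_n\chi_n^{1/n}\le1$, and $\Sigma(\nu)\ge0$ for every stationary refinement $\nu$ of $\pi$.
\end{enumerate}
If they fail, then $f(\al,\beta)<\BB(\pi)$.
\end{theorem}

The two parts of (3) are the Kesten-Stigum condition and the complexity condition of the cavity method. Define $\al_{\mathrm{cond}}(\beta)$ as the infimum of the densities at which no replica symmetric solution gives the free energy. The theorem states that
\begin{equation}\label{e.cond}
\al_{\mathrm{cond}}(\beta)=\inf\Bigl\{\al>0\ :\ \inf_{\nu\text{ refines }\pi}\Sigma(\nu)<0\ \text{ for every solution }\pi\Bigr\}.
\end{equation}

The result can also be phrased as a comparison between the first two levels of the M\'ezard-Parisi hierarchy. For $m\in(0,1]$ and an arbitrary law $\nu$ of a pair $(x,y)\in[0,1]^2$, the one-step functional is
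\begin{equation}\label{e.P}
\PP(\nu,m):=\frac1m\E\log\E_x\bigl[V(y)^m\bigr]-\frac{\al(K-1)}m\E\log\E_x\bigl[U(y)^m\bigr],
\end{equation}
where $\E_x$ is the conditional expectation given $x,d_0,d_1$. For $\beta<\infty$, let $f_{\mathrm{RS}}$ be the infimum of $\BB$ over all probability measures on $[0,1]$, and let $f_{\mathrm{1RSB}}$ be the infimum of $\PP$.

\begin{corollary}\label{c.onestep}
For every $K\ge 3$, $\al>0$ and $\beta<\infty$, we have $f=f_{\mathrm{RS}}$ if and only if $f_{\mathrm{1RSB}}=f_{\mathrm{RS}}$.
\end{corollary}

The earlier proofs of the replica symmetric formula for $K$-SAT that we know of require $\al$ or $\beta$ to be small enough for a contraction or uniqueness argument \cite{Tal01,MS,Pan14,Uniq}. For large $K$, replica symmetry is known to fail near the satisfiability threshold at low temperature \cite{CMR}. The closest results to Theorem~\ref{t.main} are those of Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a \cite{CKPZ} and of Coja-Oghlan, Kapetanopoulos and M\"uller \cite{CKM}. They locate the condensation threshold of symmetric models, such as graph coloring, in which the replica symmetric value is the annealed one. Regular $K$-SAT with large $K$ is treated in \cite{BC}. In random $K$-SAT itself, the marginals depend on the whole neighborhood of a variable, and the annealed value is already wrong at low density.

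\smallskip

The implication from (1) to (2) follows from the interpolation bound of \cite{FL,PT}, and our task is to prove a matching lower bound. We condition on the neighborhoods of radius $r$, as in \cite{CP,DSS,BBS}, and plant an assignment whose marginals approximate those of $\mu$. In place of a second moment, we estimate the relative entropy of the planted formula by the Aizenman-Sims-Starr scheme \cite{ASS}, following the strategy of \cite{CKPZ}. This produces a complexity functional with one unknown for each pair of neighborhoods on the two sides of an edge. The main difficulty is that the criterion only concerns unknowns that depend on one side. We remove the dependence on the other side by showing that its total effect on the planted measure is small in relative entropy. The summability needed for this is a consequence of (2). No convexity of the interaction is used in the lower bound.

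\smallskip

Our second result relates $f(\al,\infty)$ to the number $Z_N$ of assignments that satisfy every clause of $\Phi_N$.

\begin{theorem}\label{t.count}
If $f(\cdot,\infty)$ is finite and continuous at $\al$, then $N^{-1}\log Z_N$ converges to $f(\al,\infty)$ in probability. In particular, for all but countably many $\al<\al_{\mathrm{cond}}(\infty)$,
\[
\lim_{N\to\infty}\frac1N\log Z_N=\BB(\pi)\qquad\text{in probability},
\]
where $\pi$ is any replica symmetric solution with $\beta=\infty$ that satisfies \textup{(2)}.
\end{theorem}

The second sentence follows from the first and Theorem~\ref{t.main}, since $f(\cdot,\infty)$ is monotone. We do not evaluate \eqref{e.cond} numerically, and we do not show that the densities at which the criterion holds form an interval.

\subsection*{Organization of the paper}
In Section~\ref{s.prelim}, we rewrite $\BB$ and $\Sigma$ in terms of entropies and prove that (1) implies (2). In Section~\ref{s.local}, we prove that (2) implies (3) and construct the local approximations of $\mu$. Section~\ref{s.planted} contains the cavity computation for planted models and can be read independently. We prove Theorem~\ref{t.main} and Corollary~\ref{c.onestep} in Section~\ref{s.main}, and Theorem~\ref{t.count} in Section~\ref{s.count}.

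\section{Replica symmetric solutions}\label{s.prelim}

In this section and the next, we fix a replica symmetric solution $\pi$. We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy, and set $D:=\al K(K-1)$.

\subsection{Moments}
The next lemma allows us to treat $\beta=\infty$ together with finite~$\beta$.

\begin{lemma}\label{l.moments}
We have $\E X_0(x)^{-q}<\infty$ for every $q>0$. In particular, $1/x$ and $1/(1-x)$ have finite moments of all orders under $\pi$.
\end{lemma}

\begin{proof}
The variable $\xi:=-\log X_0(x)$ is finite, and is the sum of a Poisson number, with mean $c:=\al K/2$, of independent copies of $\ell:=-\log(1-bx_1\cdots x_{K-1})$. Since $K\ge3$ and $1-x_1$ has the law of $X_1/V\ge X_1/2$, the variable $\ell$ is stochastically dominated by $\log2+\min(\xi',\xi'')$, where $\xi',\xi''$ are independent copies of $\xi$.

Let $M:=e^{2ce+2}$ and $\delta:=1/(2cM)$. Choose $\la\in(0,1]$ such that $\P(\xi>1/\la)\le\delta$, and let $m(t):=\E e^{\la\min(\xi,t)}$. Then
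\[
m(t)\le\exp\bigl(c\,\E e^{\la\min(\ell,t)}\bigr)\le\exp\bigl(2ce+2c\delta\,m(t)\bigr).
\]
Hence $m$ never takes the value $M$. As $m$ is continuous and $m(0)=1$, we get $\E e^{\la\xi}\le M$. Whenever $\E e^{\la\xi}$ is finite, we have $\P(\ell>t)\le Ce^{-2\la t}$, and therefore $\E e^{3\la\xi/2}$ is finite. The claim follows by iteration.
\end{proof}

\subsection{The tree}\label{ss.tree}
Let $\T$ be the random tree rooted at a variable $o$ in which each variable has a Poisson number of child clauses, with mean $\al K$, and each clause has $K-1$ child variables. The edges carry independent uniform signs. Variables and clauses are called nodes.

We attach to each variable $j$ a probability measure $\eta_j$ on $\{\pm1\}$, called its message. For $j\ne o$, let $x_j$ be the $\eta_j$-probability that the literal of $j$ in its parent clause is false. We require that $\eta_j(s)$ be proportional to $\prod_a\hat\eta_a(s)$, where $a$ runs over the children of $j$ and
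\[
\hat\eta_a(s):=1-b\,\mathbf 1_{\{s\text{ falsifies the literal of $j$ in $a$}\}}\prod_{k\text{ child of }a}x_k.
\]
We also require that, given the first $n$ generations, the $x_j$ with $|j|=n$ be independent with law $\pi$. Since $\pi$ is a solution, such messages exist by the Kolmogorov extension theorem. They may involve randomness beyond that of $\T$. The restriction of $\mu$ to the first $n$ generations is defined as the Gibbs measure of this finite formula, with the weights $\eta_j$ on the last generation. We denote by $\mu_u$ the marginal of $\mu$ on the variable $u$, or on the $K$ variables of the clause $u$.

We often use the following consequence of the Mecke formula. The expectation of a sum over $\{|w|=n\}$ is $D^n$ times an expectation along a fixed path of $n$ clauses, with an independent copy of $\T$ attached to each variable of these clauses. The law of this object is invariant under reversal of the path. In particular, the expectation of a sum over the clauses containing $o$ is $\al K$ times an expectation for one clause $a$ that receives $K$ independent messages. Expectations involving a single clause will refer to this law.

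Each of $\mu_o$, $\mu_a$, and $\mu_j$ for $j\in a$ is a product of messages and, for $\mu_a$, of the clause weight. The respective normalizing constants are $V$, $U$ and $U$. Taking logarithms, the terms that contain messages cancel in expectation, and we find that
\begin{equation}\label{e.entropyform}
\BB(\pi)=\mathcal S-\beta\mathcal E,\qquad
\mathcal S:=\E H(\mu_o)+\al\,\E\Bigl[H(\mu_a)-\sum_{j\in a}H(\mu_j)\Bigr],
\end{equation}
where $\mathcal E:=\al\,\E\mu_a(a\text{ is violated})$. When $\beta=\infty$, we have $\mathcal E=0$ and $\BB(\pi)=\mathcal S$.

\subsection{Channels}
A \emph{channel} is a Markov kernel from $\{\pm1\}$ to some output space. We identify a channel with the law of the posterior distribution of a uniform input. The Wasserstein distance between these laws, denoted by $\dist$, makes the set of channels compact. Choosing a channel at random, independently of the input, and revealing the choice amounts to averaging these laws; this is how we understand expectations of channels. If two channels have the same output space, and their output laws are within $\delta$ in total variation for each input, then a coupling of the outputs shows that they are within distance $4\delta$.

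Suppose that spins $s=(s_1,\dots,s_d)$ with joint law $\rho$ are sent independently through channels $W_1,\dots,W_d$, with outputs $Y=(Y_1,\dots,Y_d)$. We write
\begin{equation}\label{e.J}
J:=\sum_pI(s_p;Y_p)-I(s;Y)=\KL\Bigl(\mathcal L(Y)\,\Big\|\,\bigotimes_p\mathcal L(Y_p)\Bigr)\in[0,d\log2].
\end{equation}
This is a continuous function of $(\rho,W_1,\dots,W_d)$.

Let $(x,W)$ be a random pair, where $x$ has law $\pi$ and $W$ is a channel whose input is the value of a literal. Given $(x,W)$, let the literal be false with probability $x$, and let $y$ be the posterior probability of this event given the output. The law $\nu$ of $(x,y)$ is a refinement of $\pi$. Now attach independent copies of $(x,W)$ to the $K$ variables of a clause, or to the variables of the first generation of $\T$. Denote by $\Jcl$ and $\Jst$ the resulting values of \eqref{e.J}, the spins being drawn from $\mu$. We claim that
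\begin{equation}\label{e.SigmaJ}
\Sigma(\nu)=\al(K-1)\,\E\Jcl-\E\Jst.
\end{equation}
Indeed, by Bayes' formula, $U(y)/U(x)$ and $V(y)/V(x)$ are the densities of the law of $Y$ with respect to the law that $Y$ would have if the spins were drawn independently from their messages. The two expectations in \eqref{e.Sigma} thus exceed $\E\Jcl$ and $\E\Jst$ by one relative entropy for each output. These terms all have the same mean, and the expected numbers of them are $K$ and $D$. They therefore cancel in \eqref{e.Sigma}.

\subsection{Upper bound}\label{ss.upper}
For $\beta<\infty$, the interpolation bound of \cite{FL,PT} states that
\begin{equation}\label{e.PT}
f(\al,\beta)\le\PP(\nu,m)\qquad\text{for all $\nu$ and all $m\in(0,1]$.}
\end{equation}
It is stated in \cite{PT} for even $K$, but for $K$-SAT the proof only uses the convexity of $t\mapsto t^K$ on $[0,1]$; see also \cite{DSS}. When $\nu$ refines $\pi$, we have $\PP(\nu,1)=\BB(\pi)$. Moreover, $V(x)/2\le\E_xV(y)^m\le2$ and $U(x)\le\E_xU(y)^m\le1$. For such $\nu$, the bound \eqref{e.PT} thus extends to $\beta=\infty$ by dominated convergence. The functions $m\mapsto\log\E_xV(y)^m$ and $m\mapsto\log\E_xU(y)^m$ are convex, so we can differentiate from the left under the expectation and obtain that
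\[
\PP(\nu,1-\delta)=\BB(\pi)+\delta\,\Sigma(\nu)+o(\delta).
\]
This shows that $f(\al,\beta)\le\BB(\pi)$, and that (1) implies (2) in Theorem~\ref{t.main}.

\section{Local approximation of the Gibbs measure}\label{s.local}

\subsection{The Kesten-Stigum condition}
The following proposition shows that (2) implies (3).

\begin{proposition}\label{p.KS}
If $\Sigma(\nu)\ge0$ for every refinement $\nu$ of $\pi$, then $\limsup_n\chi_n^{1/n}\le1$.
\end{proposition}

\begin{proof}
Let $a_n:=\E\sum_{|w|=n}I_\mu(\si_o;\si_w)$. By Pinsker's inequality, $\chi_n\le2a_n$, so it suffices to show that $\sum_nu^na_n$ is finite for each $u\in(0,1)$.

Let $Q_n$ be the intensity measure of the points $(x_o,W_w)$ with $|w|=n$. Here $x_o:=\eta_o(-1)$, and $W_w$ is the channel from $\si_o$ to $\si_w$ given by $\mu$. Set $Q:=\sum_{n=0}^Lu^nQ_n$. The first marginal $\bar Q$ of $Q$ has a density with respect to $\pi$. Suppose first that this density is bounded. For small $\delta>0$, we apply \eqref{e.SigmaJ} to the law of $(x,W)$ given by
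\[
\delta Q+(\pi-\delta\bar Q)\otimes\delta_{W_\emptyset},
\]
where $W_\emptyset$ is the channel with constant output. The quantity $J$ vanishes unless at least two inputs are drawn from $\delta Q$. If exactly two are, then $J$ is the mutual information of their outputs. Larger numbers of such inputs contribute $O(\delta^3)$.

Two inputs drawn from $Q_n$ and $Q_m$ in the same clause form a path of length $n+m+1$, and contribute $\delta^2a_{n+m+1}/D$. Such pairs appear in \eqref{e.SigmaJ} with total weight
\[
\al(K-1)\binom K2-\al K\binom{K-1}2=\frac D2.
\]
Two inputs in different clauses containing $o$ contribute $\delta^2a_{n+m+2}/D^2$, with weight $-D^2/2$. The assumption therefore gives
\begin{equation}\label{e.quadratic}
A:=\sum_{n,m=0}^Lu^{n+m}a_{n+m+1}\ge\sum_{n,m=0}^Lu^{n+m}a_{n+m+2}.
\end{equation}
If the density of $\bar Q$ is unbounded, we restrict $Q$ to the set where it is at most $C$, and obtain \eqref{e.quadratic} by monotone convergence as $C\to\infty$.

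Multiplying \eqref{e.quadratic} by $u$ and shifting $m$, we get $(1-u)A\le\sum_{n\le L}u^na_{n+1}$. On the other hand, $A\ge\sum_{n\le L}(n+1)u^na_{n+1}$. Hence
\[
\sum_{n=0}^L\bigl((1-u)(n+1)-1\bigr)u^na_{n+1}\le0
\]
for every $L$. All but finitely many of the coefficients in parentheses exceed $1$, so the series converges.
\end{proof}

\subsection{Thinning}
For the rest of this section, we assume that $\limsup_n\chi_n^{1/n}\le1$, and we fix $z\in(0,1)$. Delete each clause of $\T$ with probability $1-z$, and let $\T_z$ be the component of the root. Give to each variable of $\T_z$ the \emph{mark} $\prod_a\hat\eta_a$, the product being over its deleted children. We encode marks as infinite strings of bits. Then $\T_z$ is the tree with parameter $z\al$, equipped with independent marks, and $\mu$ restricts to a Gibbs measure on $\T_z$ in which the marks act as external fields.

Let $(A_u)$ be a family of nonnegative random variables indexed by nodes of $\T_z$. We say that it \emph{decays} if the expected sum over generation $n$ is at most $C\gamma^n$ for some $\gamma<1$. We say that it is \emph{tame} if, for every $q\ge1$, the expected sum of $A_u^q$ over generation $n$ is at most $C_q(D+1)^n$. Products of tame families are tame. By H\"older's inequality with a large exponent on the tame factor,
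\begin{equation}\label{e.holder}
\text{a bounded decaying family multiplied by a tame family decays.}
\end{equation}
The size of generation $n$ has $L^2$ norm at most $C(D+1)^n$. Hence a single random variable with moments of all orders defines a tame family. By Lemma~\ref{l.moments}, this applies to $1/\Var_\mu(\si_o)$.

For two variables $i$ and $w$, let
\[
\iota(i,w):=\frac{|\Cov_\mu(\si_i,\si_w)|}{\Var_\mu(\si_i)}
=\bigl|\mu(\si_w=1\mid\si_i=1)-\mu(\si_w=1\mid\si_i=-1)\bigr|.
\]
If we modify a part of the tree that is separated from $w$ by $i$, then $\mu_w$ changes by at most $\iota(i,w)$ in total variation. In $\T_z$, the expected sum of $\Cov_\mu(\si_o,\si_w)^2$ over generation $n$ is $z^n\chi_n$. By \eqref{e.holder} and reversal of paths,
\begin{equation}\label{e.decay}
\text{the families $\iota(o,w)^2$ and $\iota(w,o)^2$ decay.}
\end{equation}
Given the marked tree above generation $n$, the marginal $\mu_o$ is a function of the independent messages of that generation. By the Efron-Stein inequality and \eqref{e.decay}, its conditional variance tends to zero. Thus all messages and marginals are measurable functions of the marked tree $\T_z$. (In the terminology of \cite{AB}, the thinned recursion is endogenous.) In particular, we can use the mass transport principle for functions of them.

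\subsection{Consistent local marginals}\label{ss.rho}
For a node $u$ and an integer $r\ge1$, let $\mu^r_u$ be the conditional expectation of $\mu_u$, in the tree rooted at $u$, given the ball of radius $r$ around $u$. This ball is understood to include the signs and the first $r$ bits of each mark. By martingale convergence, $\mu_u^r\to\mu_u$ as $r\to\infty$.

The laws $\mu^r_u$ need not be consistent, and we correct them as follows. Let $c$ be a clause, and let $p_j$ be the marginal of $\mu_c^r$ at $j\in c$. Sample spins from $\mu_c^r$. Independently for each $j$, keep the value $s$ at $j$ with probability $\min(1,\mu_j^r(s)/p_j(s))$, and flip it otherwise. The resulting law $\tilde\mu_c^r$ has marginals $\mu_j^r$. For $\ep\in(0,1)$, set
\begin{equation}\label{e.rho}
\rho_j:=\mu_j^r,\qquad\rho_c:=(1-\ep)\tilde\mu_c^r+\ep\bigotimes_{j\in c}\mu_j^r.
\end{equation}
These laws have full support and are consistent. They are the marginals of a Markov field $\rho$ on $\T_z$.

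Under $\mu$, the law of the spins in the branch behind a variable $i$, given $\si_i$, does not depend on the rest of the tree. This is not true for $\rho$, and the discrepancy is spread over a number of clauses which is exponential in $r$. The next proposition shows that its total is nevertheless small.

Let $T$ be a copy of $\T_z$ with root $i$. Attach to $i$ one more edge, with a uniform sign, leading to a clause whose other variables carry independent copies of $\T_z$. Call this new branch $T'$. The result is the tree seen from a typical edge. Let $T''$ be an independent copy of $T'$, attached in its place with the same sign. We use primes and double primes for the objects associated with $(T,T')$ and $(T,T'')$. Denoting by $\si_T$ the spins in $T$, we define
\[
\KK:=\sum_{s=\pm1}\rho'_i(s)\,\KL\bigl(\rho'(\si_T\in\cdot\mid\si_i=s)\,\big\|\,\rho''(\si_T\in\cdot\mid\si_i=s)\bigr).
\]

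\begin{proposition}\label{p.oneside}
There exists $C<\infty$, not depending on $\ep$, such that
\[
\limsup_{r\to\infty}\E\KK\le C\ep.
\]
\end{proposition}

\begin{proof}
We write $\Delta$ for the difference between primed and double-primed quantities. We proceed in two steps.

\smallskip
\emph{Step 1.} We establish bounds that are uniform in $r$. For a variable $w$ of $T$, the total variation $|\Delta\mu_w|$ is at most $\iota(i,w)$. For a clause $c$ with parent $w$, we have $|\Delta\mu_c|=|\Delta\mu_w|$. The number of children of $w$ is tame, so the family $|\Delta\mu_u|^2$ decays by \eqref{e.holder} and \eqref{e.decay}.

By mass transport, the expected sum of $|\Delta\mu_u^r|^2$ over a generation can be computed in the tree rooted at $u$. It is a constant times $\E\sum_e|\Delta_e\mu_u^r|^2$. Here $e$ runs over the edges at the corresponding distance from $u$, and $\Delta_e$ is the effect of resampling the branch beyond $e$. If $e$ is outside the ball of radius $r$, then $\Delta_e\mu_u^r=0$. Otherwise, $\Delta_e\mu_u^r$ is the conditional expectation of $\Delta_e\mu_u$ given the balls of radius $r$ before and after resampling. By Jensen's inequality, the family $|\Delta\mu_u^r|^2$ decays uniformly in $r$.

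The inverses of the one-spin marginals of $\mu_u$ and $\mu_u^r$ have moments of all orders, uniformly in $r$, by Lemma~\ref{l.moments} and Jensen's inequality. By mass transport again, they form tame families.

\smallskip
\emph{Step 2.} By the chain rule, $\KK=\sum_c\kappa_c$, where the sum is over the clauses of $T$. If $w$ denotes the parent of $c$, then
\[
\kappa_c:=\sum_s\rho'_w(s)\KL\bigl(\rho'_c(\cdot\mid\si_w=s)\,\|\,\rho''_c(\cdot\mid\si_w=s)\bigr)\le\KL(\rho'_c\,\|\,\rho''_c).
\]
Every atom of $\rho''_c$ has mass at least $\ep\prod_{j\in c}\min_s\rho''_j(s)$. Moreover, $\rho_c$ is a Lipschitz function of $\mu_c^r$ and $(\mu_j^r)_{j\in c}$, with a constant controlled by the inverses of the one-spin marginals. Bounding the relative entropy by the chi-square divergence, we obtain that
\[
\kappa_c\le\ep^{-1}A_c\Bigl(|\Delta\mu_c^r|^2+\sum_{j\in c}|\Delta\mu_j^r|^2\Bigr)
\]
for a family $(A_c)$ that is tame uniformly in $r$. By Step~1 and \eqref{e.holder}, the family $(\kappa_c)$ decays uniformly in $r$, and its sum over each generation is uniformly integrable. We may thus let $r\to\infty$ term by term in $\E\sum_c\kappa_c$.

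For $r=\infty$, the conditional law of the children of $c$ given $\si_w=s$ is
\[
(1-\ep)\,\mu_c(\cdot\mid\si_w=s)+\ep\bigotimes_{j\in c\setminus\{w\}}\mu_j.
\]
The first term depends only on the descendants of $c$, and is the same for $T'$ and $T''$. By convexity of the relative entropy, $\kappa_c\le\ep\sum_j\KL(\mu'_j\|\mu''_j)$, the sum being over the children of $c$. The family $\KL(\mu_j'\|\mu_j'')$ decays, by the chi-square bound and \eqref{e.holder}. This completes the proof.
\end{proof}

\section{Planted models with types}\label{s.planted}

\subsection{The model}
We consider finitely many variable types $v$, clause types $c$ and edge types $\tau$. A variable of type $v$ has a fixed list of \emph{ports}, a clause of type $c$ has $K$ \emph{slots}, and each port and slot has an edge type. We are given densities $n_v,m_c>0$, with sums $n$ and $m$. They determine the densities $p_\tau$ of ports and $q_\tau$ of slots of type $\tau$, and we assume that $q_\tau<p_\tau$. We are also given laws of full support $\rho_\tau,\rho_v$ on $\{\pm1\}$ and $\rho_c$ on $\{\pm1\}^K$. We assume that $\rho_v=\rho_\tau$ if $v$ has a port of type $\tau$, and that the marginal of $\rho_c$ at a slot of type $\tau$ is $\rho_\tau$.

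Given labelled variables and clauses with types, a \emph{graph} $G$ is an injection of the slots into the ports that preserves edge types. Ports outside the image are \emph{free}. An assignment $\si$ of spins to the variables gives a spin to each port and slot. The \emph{class} of a variable or clause consists of its type and its spins.

For $\la>0$, let $\cc$ be a vector of independent Poisson variables indexed by the classes, with means $\la n_v\rho_v(s)$ and $\la m_c\rho_c(s)$. In the \emph{planted model}, given $\cc$, the pair $(G,\si)$ is uniform among those with class counts $\cc$. In the \emph{null model}, $G$ is a uniform graph on the same variables and clauses. Call $\cc$ regular if each coordinate is within $\la^{2/3}$ of its mean. Irregular vectors have probability smaller than any power of $\la$. They contribute negligibly to all expectations below, and we ignore them.

Let $\Delta(\cc)$ be the relative entropy of the planted law of $G$ with respect to its null law, given $\cc$. A pair $(G,\si)$ is obtained by choosing the spins of the variables and clauses, and then an injection that preserves both edge types and spins. By Stirling's formula, the number of pairs divided by the number of graphs is $\exp(\la S+o(\la))$, where
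\[
S:=\sum_vn_vH(\rho_v)+\sum_cm_c\Bigl(H(\rho_c)-\sum_{\text{slots of }c}H(\rho_\tau)\Bigr).
\]
Since $H(G,\si)=H(G)+H(\si\mid G)$, it follows that in the planted model,
\begin{equation}\label{e.HS}
H(\si\mid G,\cc)=\la S+\E\Delta(\cc)+o(\la).
\end{equation}

The \emph{random star} is the local limit of a variable together with its clauses. Its center has type $v$ with probability $n_v/n$. Independently, each port of type $\tau$ is occupied with probability $m_c/p_\tau$ by any given slot of type $\tau$ of the clause type $c$, and is free with probability $1-q_\tau/p_\tau$. These choices form the \emph{shape} of the star. The remaining slots of its clauses are called \emph{outer}. Given the shape, the spins form the Markov field with marginals $\rho_v$ and $\rho_c$.

Let $W=(W_\tau)$ be a family of channels. Send the spin at each outer slot of type $\tau$ through $W_\tau$, and let $\Jst$ be the quantity \eqref{e.J}, given the shape. Define $J_c$ in the same way for the $K$ slots of a clause of type $c$, and set
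\[
\DD(W):=n\,\E\Jst-(K-1)\sum_cm_cJ_c.
\]
Finally, choose a variable type $v$ and one of its ports of type $\tau$ with probability $n_v/p_\tau$. Leave this port free, and treat the other ports as in the random star. Let $(\mathcal TW)_\tau$ be the channel from the central spin to the shape and the outputs.

\begin{proposition}\label{p.cavity}
There exists a family $W$ such that $W=\mathcal TW$ and
\[
\limsup_{\la\to\infty}\la^{-1}\E\Delta(\cc)\le\DD(W).
\]
\end{proposition}

\subsection{Cavity computation}
We prove Proposition~\ref{p.cavity} in four steps. All probabilities refer to the planted model.

\smallskip
\emph{Step 1.} We first add a small amount of side information, as in \cite{Mon,CKPZ}. Let $\xi_i$ be the list of spins of the variable $i$ and of the variables that share a clause with it. Pin each variable independently with probability $\theta\le\la^{-1/2}$. Let $\OO$ consist of $G$, the pinned set, and $\xi_i$ for each pinned $i$. Denote by $h(\cc)$ the conditional entropy of $\si$ given $\OO$ when the class counts are $\cc$, and set $g(\la,\theta):=\E h(\cc)$. Clearly,
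\begin{equation}\label{e.pincost}
|g(\la,\theta)-g(\la,0)|\le C\theta\la.
\end{equation}
For any function $X$ of $(G,\si)$, differentiating with respect to the pinning probability of each variable gives
\[
-\partial_\theta H(X\mid\OO)\ge\E\sum_iI(X;\xi_i\mid\OO).
\]
Let $i_1,\dots,i_k$ be independent uniform variables, on which we condition, and take $X=(\cc,\xi_{i_1},\dots,\xi_{i_{k-1}})$. Its entropy given $G$ is at most $C_k\log\la$, so that
\begin{equation}\label{e.pin}
\int_0^{\la^{-1/2}}\delta_k\,d\theta\le\frac{C_k\log\la}\la,
\qquad\text{where }\ \delta_k:=I(\xi_{i_k};\cc,\xi_{i_1},\dots,\xi_{i_{k-1}}\mid\OO).
\end{equation}

\smallskip
\emph{Step 2.} We compute $\partial_\la g$. Choose a variable $i$ uniformly. Let $\omega$ record its class, the classes of the clauses that contain it, and which slots of these clauses occupy which ports of $i$. Let $R$ be the list of ports occupied by their other slots, and let $s$ be the list of spins of these slots. Removing $i$ and its clauses leaves a pair $(G',\si')$, with class counts $\cc'$ and observation $\OO'$.

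Given $\cc$ and $\omega$, the number of ways of reattaching the slots does not depend on $(G',\si')$. Hence $(G',\si')$ is uniform with class counts $\cc'$, and $R$ is uniform among the lists of distinct free ports with the required types and spins. Once $\omega$ is known, $\OO$ and $(\OO',R)$ carry the same information on $\si'$. The chain rule thus gives
\begin{equation}\label{e.removal}
\E[h(\cc)-h(\cc')]=H(\omega\mid\OO,i,\cc)-I(\si';R\mid\OO',\omega,\cc)=:A,
\end{equation}
and the same identity holds for each fixed $\cc$. Since the number of admissible lists $R$ is determined by $\cc$ and $\omega$, we also have
\begin{equation}\label{e.ports}
I(\si';R\mid\OO',\omega,\cc)=-\E\log P_R(s),
\end{equation}
where $P_R$ is the conditional law given $(\OO',\cc')$ of the spins at a fixed list $R$ of ports. Both terms in \eqref{e.removal} are bounded uniformly over regular $\cc$. Indeed, $\omega$ takes boundedly many values, and admissible lists form a positive fraction of all lists of free ports with the required types.

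The same identities hold when we remove a uniformly chosen clause, and we denote by $B$ the resulting value of \eqref{e.removal}. If the clause $a$ is instead chosen uniformly within one given class, the argument applies with the first term replaced by $I(\si;a\mid\OO,\cc)$, which is also bounded. Thus $h$ has bounded increments in each clause coordinate.

Differentiating the Poisson weights, we have
\[
\la\,\partial_\la g=\sum_\gamma\E\bigl[\cc_\gamma\bigl(h(\cc)-h(\cc-1_\gamma)\bigr)\bigr],
\]
where $\gamma$ runs over the classes. The clause classes contribute $\la(mB+o(1))$. For the variable classes, let $\gamma$ be the class of $i$ and write
\[
h(\cc)-h(\cc-1_\gamma)=\bigl(h(\cc)-h(\cc')\bigr)-\bigl(h(\cc-1_\gamma)-h(\cc')\bigr).
\]
The first difference contributes $\la(nA+o(1))$. The second is a sum of bounded clause increments, and the mean number of these in the class $(c,s)$ tends to $Km_c\rho_c(s)/n$. A bounded shift changes the law of $\cc$ by $o(1)$ in total variation, so the second difference contributes $\la(KmB+o(1))$. Altogether, uniformly in $\theta$,
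\begin{equation}\label{e.ASS}
\partial_\la g=nA-(K-1)mB+o(1).
\end{equation}

\smallskip
\emph{Step 3.} We pass to the limit in \eqref{e.ASS}. Let $\kappa:=\limsup\la^{-1}\E\Delta(\cc)$, and let $\Lambda\to\infty$ along a sequence that attains it. By \eqref{e.HS} and \eqref{e.pincost}, the average of $\partial_\la g$ over the rectangle $[\Lambda^{0.9},\Lambda]\times[0,\Lambda^{-1/2}]$ tends to $S+\kappa$. By \eqref{e.pin}, the average of each $\delta_k$ tends to zero. Since $\partial_\la g$ is bounded, there is a sequence of points $(\la,\theta)$ along which
\begin{equation}\label{e.goodpoints}
\la\to\infty,\qquad\liminf\partial_\la g\ge S+\kappa,\qquad\delta_k\to0\ \text{ for every }k.
\end{equation}

For a port $p$, let $w_p$ be the law of its spin given $\OO$. Let $\varpi_\tau$ be the empirical distribution of $w_p$ over the free ports of type $\tau$. Define $w'_p$ and $\varpi'_\tau$ in the same way from $\OO'$. Along a subsequence, $\varpi=(\varpi_\tau)$ converges in law. The mean of the limit $\varpi_\tau$ is $\rho_\tau$, since the empirical distribution of the spins at free ports of type $\tau$ converges to $\rho_\tau$. The limit thus defines a random channel $W_\tau$, whose output on input $s$ has law $w(s)\rho_\tau(s)^{-1}\varpi_\tau(dw)$.

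The variable that owns a uniform free port of type $\tau$ has a bounded density with respect to a uniform variable. By \eqref{e.goodpoints} and Pinsker's inequality, we have the following property.
\begin{itemize}
\item[(F)] Choose finitely many free ports of given types, independently and uniformly. The law of their spins given $\OO$, and their law given $(\OO,\cc)$, are both within $o(1)$ of $\bigotimes_pw_p$ in expected total variation.
\end{itemize}
For the same reason, $H(\omega\mid\OO,i,\cc)=H(\omega\mid\OO,i)+o(1)$, and likewise for a clause.

Up to $o(1)$ in total variation, $\omega$ is a random star and $(\si',\OO')$ is an independent copy of $(\si,\OO)$. Consider the reference law under which these two objects are exactly so distributed, and the ports in $R$ are independent uniform free ports with the required types. By Step~2, the true law is within $o(1)$ of the measure with density
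\begin{equation}\label{e.density}
\prod_{p\in R}\frac{\mathbf 1_{\{\si'_p=s_p\}}}{\rho_{\tau_p}(s_p)}
\end{equation}
with respect to this reference law. By (F), integrating out $\si'$ replaces the indicators by $w'_p(s_p)$, up to an error that vanishes in $L^1$. In the limit, the $w'_p$ are therefore the outputs $Y_p$ obtained by sending the $s_p$ independently through $W_{\tau_p}$. Together with the shape, they contain all the information on $\omega$ carried by $(\OO',R)$. With probability $1-o(1)$, neither $i$ nor any of its neighbors is pinned. Using \eqref{e.ports}, (F), and the continuity of $\varphi$ on $[0,1]$, we conclude that
\[
A\to\E\Bigl[H(\text{spins of the star}\mid Y)-\sum_{p\text{ outer}}H(s_p\mid Y_p)\Bigr],
\]
where the entropies are computed given the shape and $W$. By \eqref{e.J} and the Markov property of the star, $n$ times this limit equals
\[
\sum_vn_vH(\rho_v)+K\sum_cm_c\Bigl(H(\rho_c)-\sum_{\text{slots of }c}H(\rho_\tau)\Bigr)+n\,\E\Jst.
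\]
In the same way,
\[
mB\to\sum_cm_c\Bigl(H(\rho_c)-\sum_{\text{slots of }c}H(\rho_\tau)+\E J_c\Bigr).
\]
By \eqref{e.ASS}, the derivative $\partial_\la g$ tends to $S+\E\DD(W)$, and so $\kappa\le\E\DD(W)$.

\smallskip
\emph{Step 4.} It remains to show that $W=\mathcal TW$ almost surely, since we can then choose a realization with $\DD(W)\ge\kappa$. Choose a uniform free port $p$ of type $\tau$, and remove its variable together with its clauses. The description \eqref{e.density} still applies, with the star that appears in the definition of $(\mathcal TW)_\tau$.

Apply (F) to the ports in $R$ and to one more uniform free port $p_0$. As \eqref{e.density} does not involve $p_0$, we get that $w_{p_0}-w'_{p_0}\to0$ in probability. Hence $\varpi$ and $\varpi'$ are asymptotically equal. Given $\varpi$, the law of $w_p$ is $\varpi_\tau$, by definition. Given $\varpi'$, the argument of Step~3 shows that $w_p$ is asymptotically the posterior law of the central spin, with prior $\rho_\tau$, for the channel $(\mathcal TW)_\tau$. Comparing these two descriptions of the limit law of $(\varpi,w_p)$ gives $W_\tau=(\mathcal TW)_\tau$. \qed

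\section{Proof of Theorem~\ref{t.main}}\label{s.main}

It remains to show that (3) implies $f(\al,\beta)\ge\BB(\pi)$. We assume (3), and fix an auxiliary inverse temperature $\beta'<\infty$.

\subsection{Conditioning on neighborhoods}
Fix $z$, $\ep$ and $r$ as in Section~\ref{s.local}. For a directed edge $u\to u'$ of a marked formula or tree, define its \emph{view} of depth $0$ as the sign of the edge, the nature of $u$, and the first $r$ bits of its mark if $u$ is a variable. Its view of depth $k+1$ consists of its view of depth $0$ and of the multiset of views of depth $k$ of the other edges pointing to $u$. The type of an edge is the pair $\tau=(t,t')$ of its two views of depth $r$, where $t$ is the view from the variable to the clause. The type of a node consists of the types of its edges and of its truncated mark.

The type of an edge determines the ball of radius $r$ around its variable, and the type of a clause determines the ball of radius $r$ around it. The laws \eqref{e.rho} are thus functions of the types, and they satisfy the consistency assumptions of Section~\ref{s.planted}. There are now countably many types, with densities given by $\T_z$, and $p_\tau=q_\tau$. The objects $S$, $\mathcal T$ and $\DD$ still make sense, and the random star is the first generation of $\T_z$ with its types. We also set $e:=z\al\,\E\rho_a(a\text{ is violated})$.

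\begin{proposition}\label{p.lower}
There exists a family of channels $W=\mathcal TW$, indexed by these edge types, such that $\DD(W)\ge0$ and
\begin{equation}\label{e.lower}
f(z\al,\beta')\ge S-\beta'e-2\beta'\sqrt{2K\al\,\DD(W)}.
\end{equation}
\end{proposition}

\begin{proof}
Consider a random formula of density $z\al$, and give independent marks to its variables. The marks do not enter the energy. We may let the literals be independent, since this affects only $O(1)$ clauses on average. Given the degrees, the slots are then matched to the ports by a uniform bijection. Any rematching that respects edge types preserves all views of depth at most $r$, by induction on the depth. Conditionally on the types, the bijection is therefore uniform among those that respect edge types; this observation is taken from \cite{BoCa}.

Fix $\delta>0$ and finite sets of variable types and clause types. Delete the nodes of other types, and the clauses that contain a deleted variable. Then delete each remaining clause with probability $\delta$. Given the surviving nodes, what remains is a uniform graph in the sense of Section~\ref{s.planted}. By the law of large numbers for local neighborhoods, its type counts divided by $N$ converge, and the limits satisfy $q_\tau<p_\tau$. Up to $o(N)$ changes, it can thus be coupled with the null model with $\la=N$.

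Let $F(G)$ be the logarithm of the partition function of this graph at inverse temperature $\beta'$. Let $\tilde S$ and $\tilde e$ be the values of $S$ and $e$ for the truncated densities. By the Gibbs variational principle and \eqref{e.HS},
\[
\E_{\mathrm{planted}}F\ge N(\tilde S-\beta'\tilde e)-o(N).
\]
Under the null model, exposing the slots one at a time gives a martingale for $F$ with at most $K\al N$ increments, each bounded by $2\beta'$. By the Azuma-Hoeffding bound on exponential moments and the entropy inequality,
\[
\E_{\mathrm{planted}}F-\E_{\mathrm{null}}F\le2\beta'\sqrt{2K\al N\,\E\Delta(\cc)}+o(N).
\]
Restoring the deleted nodes lowers $F$ by at most $\beta'$ per clause. Proposition~\ref{p.cavity} now gives \eqref{e.lower} for the truncated model, up to $\beta'$ times the density of deleted clauses.

We let $\delta\to0$ and let the finite sets increase to all types. By compactness, each channel $W_\tau$ converges along a diagonal subsequence. The law of the star converges in total variation, and its degree is uniformly integrable. By \eqref{e.J}, both $\DD(W)$ and the identity $W=\mathcal TW$ pass to the limit.
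\end{proof}

\subsection{Removing the dependence on the other side}
Let $T,T',T''$ be as in Proposition~\ref{p.oneside}. Let $\tau'=(t,t')$ and $\tau''=(t,t'')$ be the types of the edge attached to $i$ in the two trees. We show that $W_{\tau'}$ and $W_{\tau''}$ are close when $\KK$ is small.

The types of the nodes outside a branch depend on that branch only through its view. Given all these types, the branch is thus distributed as a copy of $\T_z$ conditioned on its view. Iterating the identity $W=\mathcal TW$, we obtain the following description of $W_{\tau'}$, for every $k\ge1$. Sample $T$ conditionally on $t$, and sample its spins from $\rho'$ conditionally on the input $\si_i$. Then output $T$, and send the spin of each variable $j$ of generation $k$ through $W_{\tau_j}$, where $\tau_j$ is the type of the edge above $j$. (Revealing all of $T$, rather than its types up to generation $k$, adds no information on the input.)

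The same description holds for $W_{\tau''}$, with $\rho''$ in place of $\rho'$. When $k>r+1$, the types $\tau_j$ are the same in the two descriptions, so only the law of the spins differs. It follows that
\begin{equation}\label{e.close}
\dist(W_{\tau'},W_{\tau''})\le4\sum_{s=\pm1}\E\Bigl[\bigl\|\rho'(\si_T\in\cdot\mid\si_i=s)-\rho''(\si_T\in\cdot\mid\si_i=s)\bigr\|_{\mathrm{TV}}\,\Big|\,\tau',\tau''\Bigr].
\end{equation}

\subsection{Passing to the limit}
We let $z\to1$ along a sequence. For each $z$, we choose $\ep$ small and then $r$ large, so that the following quantities tend to zero:
\begin{itemize}
\item the expectation $\E\KK$, which is possible by Proposition~\ref{p.oneside};
\item the expected distances between $\rho_u$ and $\mu_u$, for variables and for clauses;
\item the expectation of $|x-\E[x\mid\tau']|$, where $x$ is the message of $i$ in $T$, expressed as the probability that the literal on the attached edge is false.
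\end{itemize}
Then $S\to\mathcal S$ and $e\to\mathcal E$. The inverse of $\rho'_i(s)$ has bounded moments, so \eqref{e.close} and Pinsker's inequality give
\begin{equation}\label{e.close2}
\E\dist(W_{\tau'},W_{\tau''})\to0.
\end{equation}
The sign of the edge is part of its type, and we use it to regard $W_\tau$ as a channel on the value of the literal. Along a subsequence, the pair $(x,W_{\tau''})$ converges in law. Its first coordinate has law $\pi$, so the limit defines a refinement $\nu$ of $\pi$.

For each variable $j$ in the first generation of $\T_z$, write $\tau_j=(t_j,t'_j)$. Replace $W_{\tau_j}$ by $\hat W_j:=W_{(t_j,t''_j)}$, where the $t''_j$ are the views of new independent branches with the same signs. By the Mecke formula and \eqref{e.close2}, the expectation of $\sum_j\dist(W_{\tau_j},\hat W_j)$ tends to zero. The pairs $(x_j,\hat W_j)$ are \emph{independent} copies of $(x,W_{\tau''})$. Moreover, the law $\rho$ of the spins of the star is asymptotically equal to $\mu$, and with probability tending to one no clause at the root was deleted in the thinning. The same remarks apply to a single clause. By the continuity and the bound in \eqref{e.J}, and by \eqref{e.SigmaJ},
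\begin{equation}\label{e.DSigma}
\DD(W)\to-\Sigma(\nu).
\end{equation}

We now check that $\nu$ is stationary. Let $\Gamma$ be the channel from $\si_i$ to the outputs at the first generation of $T$, given $(T,T')$, for the field $\rho'$ and the channels $W_{\tau_j}$. The identity $W=\mathcal TW$ states that $W_{\tau'}=\E[\Gamma\mid\tau']$. For a continuous function $g$ on $[0,1]^2$, let $\bar g(x,W)$ be the mean of $g(x,y)$, where $y$ is the posterior for the prior $x$ and the channel $W$. The function $\bar g$ is continuous, and affine in $W$. Since $x$ is asymptotically a function of $\tau'$,
\[
\E\bar g(x,W_{\tau'})-\E\bar g(x,\Gamma)\to0.
\]
The first term tends to $\int g\,d\nu$, by \eqref{e.close2}. In the second term, we replace $\rho'$ by $\mu$ and $W_{\tau_j}$ by $\hat W_j$, as above. Bayes' formula then shows that it tends to the right side of \eqref{e.stationary}.

By (3), we have $\Sigma(\nu)\ge0$, and so $\DD(W)\to0$ by \eqref{e.DSigma}. The function $f(\cdot,\beta')$ is Lipschitz, and \eqref{e.lower} yields
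\[
f(\al,\beta')\ge\mathcal S-\beta'\mathcal E\qquad\text{for every }\beta'<\infty.
\]
If $\beta<\infty$, we take $\beta'=\beta$. If $\beta=\infty$, then $\mathcal E=0$ and we let $\beta'\to\infty$. In both cases, \eqref{e.entropyform} gives $f(\al,\beta)\ge\BB(\pi)$. This completes the proof of Theorem~\ref{t.main}.

\subsection{Proof of Corollary~\ref{c.onestep}}
By \eqref{e.PT}, we have $f\le f_{\mathrm{1RSB}}\le f_{\mathrm{RS}}$, which proves one implication. For the other, let $\pi$ minimize the continuous functional $\BB$ over probability measures on $[0,1]$. We claim that $\pi$ is a replica symmetric solution.

Let $\pi'$ be the law of $X_0(x)/V(x)$, and let $q_k$ and $q'_k$ be the moments of $\pi$ and $\pi'$. Differentiating the Poisson expectation and expanding the logarithm, we find that
\[
\frac d{dt}\BB\bigl((1-t)\pi+t\pi'\bigr)\Big|_{t=0}=-D\sum_{k\ge1}\frac{b^k}k\,q_k^{K-2}(q'_k-q_k)^2.
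\]
By minimality, either $\pi'=\pi$ or $\pi=\delta_0$. The second case is excluded. Indeed, writing $u:=b2^{-K}<1/K$, Jensen's inequality gives
\[
\BB(\delta_{1/2})\le\log2-\al Ku+\al(K-1)\frac u{1-u}<\log2=\BB(\delta_0).
\]
Since $\beta<\infty$, the law $\pi'$ is carried by $(0,1)$, and the claim follows.

If $f_{\mathrm{1RSB}}=\BB(\pi)$, then the expansion in Subsection~\ref{ss.upper} shows that $\pi$ satisfies (2). By Theorem~\ref{t.main}, we get $f=\BB(\pi)=f_{\mathrm{RS}}$. \qed

\section{Proof of Theorem~\ref{t.count}}\label{s.count}

The upper bound follows from the concentration of the free energy at finite $\beta$. For the lower bound, we adapt to counting the deletion method used for the satisfiability threshold in \cite{OAI2,Pan26}. The comparison of short and long clauses in Step~1 goes back to \cite{AM}.

\smallskip
\emph{Step 1.} Let $\mathcal A$ be a set of assignments with values in $\{\pm1,*\}$, each having at most $N/2$ stars. A star makes both literals true. Let $L(\mathcal A)\le CN$ be the expected number of random $K$-clauses needed to eliminate every element of $\mathcal A$. The function $L$ is monotone and subadditive. We show that, if $\mathcal A\ne\emptyset$,
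\begin{equation}\label{e.short}
\P\bigl(d\text{ random $(K-1)$-clauses eliminate }\mathcal A\bigr)\le C^dL(\mathcal A)^{-2/3}.
\end{equation}
Call a literal bad if imposing it divides $L(\mathcal A)$ by at least $2K$, and let $p$ be the fraction of bad literals. A $K$-clause made of bad literals divides $L(\mathcal A)$ by at least $2$. Waiting for such a clause, we see that $L(\mathcal A)\le(p-2K/N)_+^{-K}+L(\mathcal A)/2$. Hence $p\le CL(\mathcal A)^{-1/K}$. A $(K-1)$-clause divides $L(\mathcal A)$ by at most $2K$ unless all its literals are bad, and this has probability at most $CL(\mathcal A)^{-(K-1)/K}$. Applying this $d$ times gives \eqref{e.short}.

\smallskip
\emph{Step 2.} If $f(\al,\infty)$ is finite, then it is positive, since a positive fraction of the variables appear in no clause. Fix $0<\phi<f(\al,\infty)$. By continuity, there is $\al_1>\al$ such that $f(\al_1,\infty)>\phi$. Extend $\Phi_N$ to a sequence of $M:=\lfloor\al_1N\rfloor$ clauses. Let $\mathcal H$ contain each point of $\{\pm1\}^N$ independently with probability $e^{-\phi N}$, and fix $\ep\in(0,1/4)$.

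For $0\le j\le N$, let $T_j$ be the largest $m\le M$ for which there is a pair $(E,\si)$ with the following properties:
\begin{itemize}
\item $E$ is a set of at most $\ep N$ variables, and $\si$ agrees outside $E$ with some element of $\mathcal H$;
\item $\si$ satisfies those of the first $m$ clauses that do not meet $E\cap\{1,\dots,j\}$.
\end{itemize}
We set $T_j=0$ if $\mathcal H$ is empty. Taking $\beta$ large in \eqref{e.f}, we see that for some $\phi'>\phi$, with high probability at least $e^{\phi'N}$ assignments violate at most $\ep N$ of the $M$ clauses. Hence $T_N=M$ with high probability.

If $T_j>T_{j-1}$, then $j$ belongs to $E$ for every pair that achieves $T_j$. At most $\ep N$ variables have this property. By symmetry among the first $j$ variables,
\begin{equation}\label{e.rare}
\P(T_j>T_{j-1})\le\ep N/j.
\end{equation}

\smallskip
\emph{Step 3.} We bound $T_j-T_{j-1}$. Let $d$ be the number of clauses that contain $j$, and extend the sequence of the other clauses indefinitely. Consider the pairs $(E,\si)$ that have the first property above and satisfy $j\in E$. Forget $\si_j$, and put stars on $E\cap\{1,\dots,j-1\}$. Let $\mathcal A_m$ be the set of resulting assignments that satisfy the first $m$ clauses not containing $j$.

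Say that $m$ is blocked if $\mathcal A_m$ is nonempty, but none of its elements can be completed at $j$ so as to satisfy the $d$ clauses. By the definition of $T_j$, the difference $T_j-T_{j-1}$ is at most $d$ plus the number of blocked times. For $m$ to be blocked, the $(K-1)$-clauses left by $\si_j=1$ and those left by $\si_j=-1$ must each eliminate $\mathcal A_m$. Given their sizes, these two families are independent. As $d$ has bounded exponential moments, \eqref{e.short} shows that $m$ is blocked with conditional probability at most $CL(\mathcal A_m)^{-4/3}$.

By the definition of $L$, the number of $m$ such that $0<L(\mathcal A_m)\le t$ has mean at most $t$ and second moment at most $2t^2$. We treat the times with $L(\mathcal A_m)>t$ by summing over dyadic scales. We treat the other times, and the term $d$, by \eqref{e.rare} and the Cauchy-Schwarz inequality. For every $t\ge1$, this gives
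\[
\E[T_j-T_{j-1}]\le Ct^{-1/3}+Ct\sqrt{\ep N/j}.
\]
Summing over $j$ with $t=\ep^{-3/8}$, we get $\E[T_N-T_0]\le C\ep^{1/8}N$. Therefore
\[
\P(T_0<\al N)\le\frac{C\ep^{1/8}}{\al_1-\al}+o(1).
\]
If $T_0\ge\al N$, then $\mathcal H$ contains a point within distance $\ep N$ of a solution of $\Phi_N$. Given $\Phi_N$, the latter event has probability at most $Z_Ne^{(\mathsf h(\ep)-\phi)N}$, where $\mathsf h$ is the binary entropy. It follows that
\[
\limsup_{N\to\infty}\P\Bigl(\frac1N\log Z_N<\phi-2\mathsf h(\ep)\Bigr)\le\frac{C\ep^{1/8}}{\al_1-\al}.
\]
We conclude by letting $\ep\to0$ and then $\phi\to f(\al,\infty)$. \qed

\end{document}
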